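\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\sU}{\mathsf U}
\newcommand{\bff}{\mathbf f}
\newcommand{\bk}{\mathbf k}
\newcommand{\br}{\mathbf r}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{\bf Vanishing dissipation limit for non-isentropic Navier--Stokes equations with arbitrarily large perturbations of shock data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
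We study the one-dimensional non-isentropic Navier--Stokes equations, with constant viscosity $\ve$ and comparable heat conductivity, near a weak shock of the Euler equations. Huang and Wang proved that the solution with exact shock data converges to the shock on finite time intervals. We show that every solution stays for all time within $2\cE_0+C\ve$ of a translate of the shock in relative entropy. Here $\cE_0$ is the initial relative entropy, which may be arbitrarily large. The admissible shock strength depends neither on the data nor on $\ve$, and the order $\ve$ is optimal. Thus weak shocks are unique and stable among vanishing dissipation limits of the classical Navier--Stokes--Fourier system. We also prove that weak viscous shocks are asymptotically stable in $L^\infty$ under arbitrarily large perturbations. This gives uniform convergence away from the shock on unbounded time intervals. The proof combines a time-discrete form of the $a$-contraction method with a local estimate which says that a region of small relative entropy cannot be invaded without dissipation.
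\end{abstract}

\section{Introduction}

We consider the non-isentropic compressible Navier--Stokes (Navier--Stokes--Fourier) system in Lagrangian coordinates,
\begin{equation}\label{ns}
\left\{\begin{aligned}
&v_t-u_x=0,\\
&u_t+p_x=\ve\Big(\frac{u_x}{v}\Big)_x,\\
&\Big(e+\frac{u^2}2\Big)_t+(pu)_x=\Big(\kappa\frac{\theta_x}{v}+\ve\frac{uu_x}{v}\Big)_x,
\end{aligned}\right.
\qquad t>0,\ x\in\R .
\end{equation}
The unknown $U=(v,u,\theta)$ consists of the specific volume $v>0$, the velocity and the temperature $\theta>0$. The gas is polytropic: $p=R\theta/v$ and $e=R\theta/(\gamma-1)$, with $R>0$ and $\gamma>1$. The viscosity and the heat conductivity are positive constants with
\begin{equation}\label{ratio}
0<\underline\nu\le \kappa/\ve\le\bar\nu .
\end{equation}
For $\ve=\kappa=0$, \eqref{ns} is the Euler system. We fix a state $U_+$. Let $U_-$ be joined to it by a $3$-shock, so that the Rankine--Hugoniot conditions hold with a speed $\sigma>0$, and the strength $\delta=u_--u_+$ is positive. The shock wave is
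\[
U^S(t,x)=U^S_0(x-\sigma t),\qquad U_0^S(x)=U_\pm\quad\text{for }\pm x>0 .
\]

For artificial viscosity, the inviscid limit in the presence of shocks was justified by Goodman--Xin \cite{GX} and, for all small BV data, by Bianchini--Bressan \cite{BB}. Less is known for physical viscosity. Hoff--Liu \cite{HL} treated isentropic flow with shock data. Huang--Wang \cite{HW} treated \eqref{ns}: if $\delta$ is small and the initial datum is exactly $U^S_0$, the solution converges to $U^S$ uniformly on $\{h\le t\le T,\ |x-\sigma t|\ge h\}$. After rescaling to $\ve=1$, that datum is a small perturbation of the viscous shock. Smallness at this scale is also required in the stability theorems for composite waves \cite{KVW,HuL}, and in the decay estimates of \cite{CW}.

A perturbation of fixed size, however small, has relative entropy of order $1/\ve$ after rescaling. Stability of the shock among inviscid limits therefore requires an estimate for arbitrarily large perturbations, with a bound on $\delta$ that does not depend on them. Kang--Vasseur \cite{KV1,KV2} obtained such an estimate for barotropic gases with suitable density-dependent viscosities; see \cite{CKV} for its application to BV solutions and \cite{EEKO} for isothermal gas. For the full Euler system, Eo--Eun--Kang \cite{EEK} obtained one for Brenner's modification of \eqref{ns}, which has a diffusion term in the first equation, with $\ve$ and $\kappa$ proportional to $\theta^2$. Zhang--Zhao \cite{ZZ} recently proved asymptotic stability of isentropic viscous shocks under large perturbations, and announced a non-isentropic version. In their theorem the bound on $\delta$ depends on the data. To our knowledge no data-independent estimate was known for \eqref{ns} itself. We prove one here.

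We use the relative entropy
\[
\eta(U|\bar U)=\frac{(u-\bar u)^2}2+R\bar\theta\,\Phi\Big(\frac v{\bar v}\Big)+\frac{R\bar\theta}{\gamma-1}\Phi\Big(\frac\theta{\bar\theta}\Big),\qquad \Phi(s)=s-1-\ln s,
\]
and we write $\cE_0=\int_\R\eta(U_0|U_0^S)\,dx$ for the initial datum $U_0$. Let $U^\sharp(x)$ be smooth and equal to $U_\pm$ for $\pm x\ge1$. By a \emph{solution} we mean a distributional solution of \eqref{ns} such that, for all $0<t_1<t_2$,
\begin{equation}\label{class}
\begin{gathered}
v,\ \theta,\ 1/v,\ 1/\theta\in L^\infty([t_1,t_2]\times\R),\qquad v-v^\sharp\in H^1(t_1,t_2;L^2),\\
u-u^\sharp,\ \theta-\theta^\sharp\in H^1(t_1,t_2;H^1),
\end{gathered}
\end{equation}
and such that $\int\eta(U(t)|U_0^S)\,dx\to\cE_0$ as $t\to0$. The volume may be discontinuous, and no bound in \eqref{class} is assumed to be uniform in $t_1$, $t_2$ or $\ve$. Our results hold for every such solution, and we do not discuss existence. For $U_0=U_0^S$ a solution is constructed in \cite{HW}; for the existence theory with large data see \cite{KS,Ka,JZ}.

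\begin{theorem}\label{thm1}
There are $\delta_0,C>0$, depending only on $\gamma,R,U_+,\underline\nu,\bar\nu$, with the following property. Let $\delta\le\delta_0$, let $\ve,\kappa>0$ satisfy \eqref{ratio}, and let $U$ be any solution with $\cE_0<\infty$. Then there is a shift $X(t)$ such that for all $t>0$
\begin{equation}\label{main1}
\int_\R\eta\big(U(t,x)\,\big|\,U_0^S(x-X(t))\big)\,dx\le2\cE_0+C\ve ,
\end{equation}
and, with $E=\cE_0+\ve$,
\begin{equation}\label{main2}
\delta^2|X(t)-\sigma t|+\int_\R\eta\big(U(t,x)\,\big|\,U^S(t,x)\big)\,dx\le C\big(E+\sqrt{tE}\big).
\end{equation}
In particular, if $\ve\to0$ and $\cE_0\to0$, at any relative rate, the solutions converge to $U^S$ in $L^\infty(0,T;L^1_{\rm loc})$ for every $T$.
\end{theorem}

\begin{theorem}\label{thm2}
Let $\delta\le\delta_0$, and let $U$ be any solution with $\ve=1$, $\kappa\in[\underline\nu,\bar\nu]$ and $\cE_0<\infty$. Let $\bar U$ be the viscous shock profile. Then the shift in Theorem \ref{thm1} can be chosen so that
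\begin{equation}\label{main3}
\lim_{t\to\infty}\|U(t,\cdot)-\bar U(\cdot-X(t))\|_{L^\infty(\R)}=0 .
\end{equation}
Consequently the solutions $U^\ve(t,x)=U(t/\ve,x/\ve)$, which have viscosity $\ve$ and conductivity $\kappa\ve$, satisfy for every $h>0$
\begin{equation}\label{main4}
\lim_{\ve\to0}\ \sup\big\{|U^\ve-U^S|(t,x):\ t\ge h,\ |x-\sigma t|\ge h\sqrt t\,\big\}=0 .
\end{equation}
\end{theorem}

\begin{remark}
For $U_0=U_0^S$ and a fixed ratio of the two coefficients, \eqref{main4} contains the convergence theorem of \cite{HW}, and extends it to all times. Estimate \eqref{main1} adds a rate, whose order in $\ve$ is optimal. Indeed, by \eqref{main3} the solution is close to a viscous profile when $t\gg\ve$, and the relative entropy of that profile with respect to any translate of $U_0^S$ is at least $c\delta\ve$. The reflection $(x,u)\mapsto(-x,-u)$ gives the same results for $1$-shocks.
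\end{remark}

\begin{remark}
We do not remove the smallness of $\delta$. Nor do we treat large perturbations of Riemann solutions that contain contact or rarefaction waves. For entropy waves, with other constitutive laws and with $\kappa\to0$ taken first, see \cite{FLV}.
\end{remark}

We now describe the proof. The flux of relative entropy contains $\theta u/v$ and $\theta_x/(v\theta)$. At a fixed time, neither the entropy nor its dissipation controls these terms where $v$ or $\theta$ is extreme, and \eqref{ns} has no diffusion in $v$ that could help. We therefore compare a weighted entropy only at discrete times, and we need three ingredients.

The first is Proposition \ref{noinv}. If the relative entropy on an interval is small at one time and little is dissipated there, it stays small on a smaller interval, whatever happens outside. In such a region the fluxes are bounded after integration in time, and the particles with extreme volume are controlled by the dissipation.

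The second is the construction of the shift. It jumps forward whenever this lowers the weighted entropy by a definite amount. An additional wide ramp in the weight then forces the entropy near the shock to be small.

The third concerns the tails of the profile, which reach into regions where nothing is known. We cut them where the entropy ceases to be small. The cutting errors are summable, because every particle in the tails crosses the shock layer at an earlier or a later time.

Several tools are borrowed. The weight, the shift equation and the nonlinear Poincar\'e inequality are adapted from Kang--Vasseur \cite{KV1}. The joint use of viscous and thermal dissipation along the shock is from \cite{HW,KVW}. The representation of $v$ is due to Kazhikhov--Shelukhin \cite{KS}, and its localization to Jiang \cite{Ji}. Estimates on the effective flux go back to Hoff \cite{Ho}. A splitting into good and bad times also appears in \cite{ZZ}.

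Section \ref{s2} treats the viscous shock. In Section \ref{s3} we construct the shift and deduce the theorems from three propositions, which are proved in Section \ref{s4}.

\medskip\noindent{\bf Notation.} The constants $C,c>0$ depend only on $\gamma,R,U_+,\underline\nu,\bar\nu$. The strength $\delta$ is always small, and $o(1)$ denotes a quantity that tends to $0$ with $\delta$, uniformly in everything else. We write $\mathcal M$ for the uncentered Hardy--Littlewood maximal operator. Statements about a single particle $x$ hold for almost every $x$.

\section{Viscous shock wave}\label{s2}

We pass to the variables $v/v_+$, $(u-u_+)/\sqrt{R\theta_+}$, $\theta/\theta_+$, $\sqrt{R\theta_+}\,x/\ve$ and $R\theta_+t/(\ve v_+)$. Then $\ve=R=1$, $U_+=(1,0,1)$, and the conductivity is $\nu=\kappa/(R\ve)$. Put
\[
c_v=\frac1{\gamma-1},\quad c_*=\sqrt\gamma,\quad \beta=\frac{\gamma+1}2,\quad \mu=1+\frac{\nu(\gamma-1)^2}{\gamma},\quad \br=\Big(-\frac1{c_*},\,1,\,\frac{\gamma-1}{c_*}\Big),
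\]
\[
P=p-\frac{u_x}v,\quad J=\frac{\nu\theta_x}{v\theta},\quad S=c_v\ln\theta+\ln v,\quad \cD=\frac{u_x^2}{v\theta}+\frac{\nu\theta_x^2}{v\theta^2},\quad D(t)=\int_\R\cD\,dx .
\]
The system reads
\begin{equation}\label{sys}
v_t=u_x=\theta-vP,\qquad u_t+P_x=0,\qquad c_v\theta_t+Pu_x=(\theta J)_x .
\end{equation}
With $\eta_*=\eta(U|U_+)$ and $q_*=(P-1)u-J(\theta-1)$, it gives four balance laws:
\begin{equation}\label{bal}
\partial_t(\eta_*,\,u,\,v-1,\,S)+\partial_x\bff=(-\cD,0,0,\cD),\qquad \bff=(q_*,\,P-1,\,-u,\,-J).
\end{equation}
By \eqref{class}, $P$ and $\theta J$ are $H^1_{\rm loc}$ in $x$ for almost every $t$, so $\bff$ has traces at each $x$. We shall often use
\begin{equation}\label{pt}
|u_x|\le\sqrt{v\theta\cD},\qquad |u_x|/v\le\sqrt{p\cD},\qquad |(\ln\theta)_x|\le C\sqrt{v\cD},\qquad |J|\le C\sqrt{\cD/v}.
\end{equation}

The next lemma is classical; see \cite{Gi,MP} and \cite[Section 2]{HW}.

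\begin{lemma}\label{prof}
We have $\sigma=c_*+O(\delta)$. System \eqref{sys} has a traveling wave $\bar U(x-\sigma t)$ of the form $\bar U=\sU(z)$, with $\sU(0)=U_-$, $\sU(1)=U_+$, $\bar u=\delta(1-z)$ and $z(0)=\frac12$. It satisfies
\[
z'=\delta k(z)z(1-z),\qquad k=\frac\beta\mu+O(\delta),\qquad \frac{d\sU}{dz}=-\delta\br+O(\delta^2),
\]
with remainders measured in $C^1[0,1]$. In particular $z'\le C\delta e^{-c\delta|x|}$, $|z''|\le C\delta z'$ and $|\bar S'|\le C\delta^2z'$.
\end{lemma}

\begin{proof}
A traveling wave satisfies $\bar v=1-\bar u/\sigma$, $\bar P=1+\sigma\bar u$ and
\[
\bar u'=\bar\theta-1+(\sigma^{-1}-\sigma)\bar u+\bar u^2,\qquad
\nu\bar\theta'/\bar v=\bar u-\sigma c_v(\bar\theta-1)+\sigma\bar u^2/2 .
\]
The Rankine--Hugoniot conditions give $\sigma-\gamma/\sigma=\beta\delta$, and therefore
\[
\bar u'+\frac{\nu(\gamma-1)}{\sigma\bar v}\,\bar\theta'=-\beta\bar u(\delta-\bar u).
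\]
For $\sigma=c_*$, the linearization at $(\bar u,\bar\theta)=(0,1)$ has one negative eigenvalue and the null vector $(1,(\gamma-1)/c_*)$. So for $\sigma$ near $c_*$ both rest points lie on a smooth center manifold $\bar\theta=\vartheta(\bar u,\sigma)$, whose slope is $(\gamma-1)/c_*+O(\delta)$ between them. On this manifold the left side of the last equation is $(\mu+O(\delta))\bar u'$.
\end{proof}

We need a form of the nonlinear Poincar\'e inequality of \cite{KV1} that tolerates an error term.

\begin{lemma}\label{poin}
For every $K>0$ there are $M_0,\epsilon_*>0$ with the following property. Let $W,\tilde W$ be functions on $(0,1)$ and let $\Xi\ge0$. If
\[
\|W\|_{2}\le K,\qquad \int_0^1z(1-z)\tilde W_z^2\,dz\le\Xi,\qquad\|W-\tilde W\|_{6}^2\le\epsilon_*\Xi,
\]
then
\[
(1+\epsilon_*)\int W^2+\frac23\int W^3\le\frac9{10}\,\Xi+M_0\,y^2,\qquad y=\int (W^2+2W).
\]
\end{lemma}

\begin{proof}
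The integral $\int z(1-z)f_z^2$ is the Dirichlet energy of a zonal function on $\mathbb S^2$, for the normalized measure. Hence $\|f-\int f\|_2^2\le\frac12\int z(1-z)f_z^2$, and the energy space embeds compactly in every $L^q$, $q<\infty$. Moreover, the sharp Sobolev inequality on $\mathbb S^2$ \cite[Theorem 4]{Be} gives $\|f\|_4^2\le\|f\|_2^2+\int z(1-z)f_z^2$.

Suppose the assertion fails for some $W_j,\Xi_j$ with $M_0=j$ and $\epsilon_*=1/j$. Since
\[
\int|W_j|^3\le\|W_j\|_2^{3/2}\|W_j\|_6^{3/2}\le C_K(1+\Xi_j^{3/4}),
\]
the $\Xi_j$ are bounded and $y_j\to0$. Along a subsequence, $\Xi_j\to\Xi$ and $W_j\to W$ in $L^4$. The function $f=1+W$ has $\|f\|_2=1$ and energy at most $\Xi$. Thus
\[
\frac9{10}\Xi\le\int W^2+\frac23\int W^3=\frac23\Big(\int f^3-1\Big)\le\frac23\big(\|f\|_4^2-1\big)\le\frac23\Xi .
\]
So $\Xi=0$ and $f=1$, which means $W_j\to0$. Since $2\int W_j=y_j-\|W_j\|_2^2$, there are $\epsilon_j\to0$ with
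\[
\|W_j\|_2^2\le y_j^2+\big(\tfrac12+\epsilon_j\big)\Xi_j,\qquad
\int|W_j|^3\le\|W_j\|_2\|W_j\|_4^2\le\epsilon_j\big(\|W_j\|_2^2+\Xi_j\big).
\]
Then the assertion holds for large $j$, a contradiction.
\end{proof}

\section{Proof of the main results}\label{s3}

Choose an initial time interval, of length at most $1$, on which $\int\eta(U|U^S_0)\,dx\le\cE_0+1$. Put $X=0$ there, and take its endpoint as the new origin of time. This changes only the constants in Theorem \ref{thm1}. So we may assume that \eqref{class} holds with $t_1=0$.

\subsection{The weighted functional}

Set
\[
\lambda=\delta^{1/4},\qquad\lambda'=\delta^{1/3},\qquad A=\delta/\lambda,\qquad L=\delta^{-1}|\ln\delta|^2,\qquad \ell=10c_*+20 .
\]
Note that $e^{-c\delta L}$ is smaller than every power of $\delta$. For $z,b\in[0,1]$ define
\[
a=1+\lambda z+\lambda' b,\qquad \Lambda(z,b;U)=a\,\eta,\qquad \eta=\eta(U|\sU(z)).
\]
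Bars denote values at $\sU(z)$, and $(\phi,\psi,\zeta)=U-\sU(z)$. We have $\eta=\frac12\psi^2+c_v\zeta+\bar p\phi-\bar\theta(S-\bar S)$. By the Gibbs relation,
\begin{equation}\label{dz}
\partial_z\eta=-\bar u_z\psi+\bar p_z\phi-\bar\theta_z(S-\bar S),\qquad|\partial_z\eta|\le C\delta(\sqrt\eta+\eta).
\end{equation}
Let $b(x)$ equal $0$ for $x\le-L$ and $1$ for $x\ge L$, and be affine in between. For $X\in\R$ and a compact interval $Z\supset[X-L,X+L]$, put
\[
\cF(t;X,Z)=\int_\R\Lambda\big(z_Z(x),\,b(x-X);\,U(t,x)\big)\,dx,
\]
where $z_Z(x)$ equals $z(x-X)$ on $Z$, $0$ to the left of $Z$, and $1$ to the right. For $Z=[X-L,X+L]$ we write $\cF_0(t;X)$, and we denote the corresponding $z_Z$ and $a$ by $\hat z(x-X)$ and $\hat a(x-X)$. Let $\cE(t;X)=\int\eta(U(t,x)|U_0^S(x-X))\,dx$. From \eqref{dz} and $\int|\hat z-1_{x>0}|\le C/\delta$ we get
\begin{equation}\label{equiv}
|\cF_0(t;X)-\cE(t;X)|\le C\lambda\,\cE(t;X)+C .
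\end{equation}

\begin{lemma}\label{forward}
There is a constant $C_0$ such that, with $g=C_0\delta^2/\lambda$, for all $X'\ge X$,
\[
\cF_0(t;X')-\cF_0(t;X)\le g\,(X'-X)-\frac12\int\big(\hat a(x-X)-\hat a(x-X')\big)\eta_*\,dx .
\]
\end{lemma}

\begin{proof}
By \eqref{dz}, $\eta\ge\frac23\eta_*-C\delta^2$. Hence $\partial_z\Lambda\ge\frac\lambda2\eta_*-C\delta^2/\lambda$ and $\partial_b\Lambda\ge\frac{\lambda'}2\eta_*-C\delta^2$. When $X$ is replaced by $X'$, both $\hat z$ and $b$ decrease pointwise, and each decrement has integral $X'-X$.
\end{proof}

\subsection{Construction of the shift}

The construction rests on the following local estimate. It assumes nothing about the solution outside the box, and it holds in both directions of time.

\begin{proposition}\label{noinv}
There is $\epsilon_0>0$ with the following property. Let $T$ be a compact time interval with $|T|\le20$, and let $t_*\in T$. If
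\[
\int_{x_0-2}^{x_0+2}\eta_*(t_*,x)\,dx+\int_T\int_{x_0-2}^{x_0+2}\cD\,dx\,dt\le\epsilon\le\epsilon_0,
\]
then $\int_{x_0-1}^{x_0+1}\eta_*(t,x)\,dx\le C\epsilon$ for all $t\in T$.
\end{proposition}

We call $X$ \emph{admissible at time $t$} if
\begin{equation}\label{adm}
\cF_0(t;X)\le\inf_{X'\ge X}\cF_0(t;X')+8g\qquad\text{and}\qquad\int_{X-L-3}^{X-L+1}\eta_*\,dx\le\delta^{2/5}.
\end{equation}
By Lemma \ref{forward} with $X'=X+\ell+1$, the first condition alone implies
\begin{equation}\label{core0}
\int_{X-L+1}^{X+L+\ell}\eta_*\,dx\le \frac{CgL}{\lambda'}\le C\delta^{5/12}|\ln\delta|^2,\qquad
\int_{X-L+1}^{X+L+\ell}z'(x-X)\,\eta_*\,dx\le CA^2 .
\end{equation}
The function $\cF_0(t;\cdot)$ is continuous and tends to $\infty$ at $+\infty$. Given $X$, choose a minimizer of it on $[X,\infty)$, add $4$, and call the result $X^\flat$. By Lemma \ref{forward}, $\cF_0(t;X^\flat)$ exceeds the minimum by at most $4g$. Applying \eqref{core0} to the minimizer, we see that $X^\flat$ is admissible.

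Let $t_0=0$. Let $t_{n+1}$ be the largest $t\le t_n+10$ with $\int_{t_n}^tD\le\delta^{1/2}$, and put $T_n=[t_n,t_{n+1}]$. Since $D$ is locally integrable, $t_n\to\infty$. The step $T_n$ is \emph{calm} if $|T_n|=10$, and \emph{violent} otherwise.

Set $X_0=0^\flat$, and suppose that $X_n$ is admissible at time $t_n$. Apply Proposition \ref{noinv} to a family of intervals with bounded overlap, and note that $z'\le C\delta$ and $\delta^{3/2}=A^2$. We obtain, for all $t\in T_n$,
\begin{equation}\label{core}
\int_{X_n-L-2}^{X_n+L+\ell-1}\eta_*\,dx\le C\delta^{2/5},\qquad\int_{X_n-L-2}^{X_n+L+\ell-1}z'(x-X_n)\,\eta_*\,dx\le CA^2 .
\end{equation}

In a violent step we put $X(t)=X_n$ on $[t_n,t_{n+1})$ and $X_{n+1}^-=X_n+10$. In a calm step we take a solution of
\begin{equation}\label{ode}
\dot X=\sigma-\frac M\delta Y_0,\quad X(t_n)=X_n,\qquad
Y_0=-\int_{X-L}^{X+L}z'(x-X)\,\partial_z\Lambda\big(z(x-X),b(x-X);U\big)\,dx,
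\end{equation}
and we let $X^-_{n+1}$ be its final value. The constant $M$ is fixed in the proof of Lemma \ref{calm}. The function $Y_0$ is continuous in $(t,X)$. By \eqref{dz} and \eqref{core}, $|Y_0|\le C\delta A$ as long as $0\le X-X_n\le\ell-10$. So a solution exists on $T_n$, and $1\le\dot X\le c_*+1$.

In both cases $X_n+10\le X_{n+1}^-\le X_n+\ell-10$. By \eqref{core0} and Proposition \ref{noinv}, $X^-_{n+1}$ satisfies the second condition in \eqref{adm} at time $t_{n+1}$. If it also satisfies the first, we put $X_{n+1}=X_{n+1}^-$. Otherwise we put $X_{n+1}=(X_{n+1}^-)^\flat$ and say that the shift \emph{jumps}. In that case
\begin{equation}\label{jump}
\cF_0(t_{n+1};X_{n+1})\le\cF_0(t_{n+1};X^-_{n+1})-4g .
\end{equation}
This defines a nondecreasing function $X\ge0$ on $[0,\infty)$.

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}

\begin{proposition}[A-priori estimate]\label{apriori}
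For all $t\ge0$, $\cF_0(t;X(t))\le\cF_0(0;0)+1$.
\end{proposition}

\begin{proposition}[Large-time behavior]\label{large}
$\|U(t,\cdot)-\bar U(\cdot-X(t))\|_{L^\infty}\to0$ as $t\to\infty$.
\end{proposition}

Proposition \ref{apriori} and \eqref{equiv} give \eqref{main1}. To bound the shift, fix $t$ and put $E=\cE_0+1$ and $\rho=X(t)+\sigma t+1$. Let $\chi$ be a cutoff equal to $1$ on $[-\rho,\rho]$, supported in $[-2\rho,2\rho]$, with $|\chi'|\le C/\rho$. Both $U$ and $U^S$ satisfy $v_t=u_x$, so
\[
\int\chi\,(v-v^S)\,dx\,\Big|_0^t=-\int_0^t\!\!\int\chi'\,(u-u^S)\,dx\,ds .
\]
On the support of $\chi'$ we have $u^S(s,x)=u^S_0(x-X(s))$. Also $|v-\bar v|\le C(\sqrt\eta+\eta)$. Hence \eqref{main1} yields
\[
|v_+-v_-|\,|X(t)-\sigma t|\le C\big(\sqrt{\rho E}+E+t\sqrt{E/\rho}\big)\le C\big(\sqrt{\rho E}+E\big).
\]
Since $\rho\le|X(t)-\sigma t|+2\sigma t+1$, it follows that $|X(t)-\sigma t|\le C(\delta^{-1}\sqrt{tE}+\delta^{-2}E)$. By \eqref{dz},
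\[
\cE(t;\sigma t)\le C\cE(t;X(t))+C\delta^2|X(t)-\sigma t| .
\]
This proves \eqref{main2}, and Theorem \ref{thm1} follows on undoing the scaling.

Proposition \ref{large} is \eqref{main3}. The shift of $U^\ve$ is $\ve X(t/\ve)=\sigma t+O(\sqrt{\ve t}+\ve)$. For small $\ve$, a point of the region in \eqref{main4} is therefore on the same side of this shift as of $\sigma t$, at distance at least $h^{3/2}/2$. So \eqref{main4} follows from \eqref{main3} and Lemma \ref{prof}. \qed

\section{A-priori estimates}\label{s4}

\subsection{Local estimates}

We begin with two bounds at a fixed time.

\begin{lemma}\label{inst}
Let $\cI$ be an interval with $1\le|\cI|\le4$. Suppose that $\int_\cI\eta_*\le H\le1$ and $\int_\cI\cD\le D_1$.

\emph{(i)} If $D_1\le1$, then $\theta\ge c$ and $u^2+(\theta-1)^2\le C\min\{H+D_1,\sqrt H\}$ on $\cI$.

\emph{(ii)} Let $x\in\cI$. If the mean of $v$ is at most $K$ on every subinterval of $\cI$ with endpoint $x$, then $\theta+u^2\le C_K(1+D_1)$ at $x$.
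\end{lemma}

\begin{proof}
On a subinterval $\cI'$, \eqref{pt} gives
\[
\osc\ln\theta\le C\Big(D_1\int_{\cI'}v\Big)^{1/2},\qquad \osc u\le\Big(D_1\int_{\cI'}v\theta\Big)^{1/2}.
\]
Moreover $\cI'$ contains a point where $\eta_*\le H/|\cI'|$, and $\int_{\cI'}v\le C(|\cI'|+H)$. For (i), take $|\cI'|=1$ and then $|\cI'|=\sqrt H$. For (ii), take $\cI'$ with endpoint $x$ and length $1/(2+2D_1)$. Then $\theta\le C_K(1+D_1)$ on $\cI'$, and $\int_{\cI'}v\theta\le C_K$.
\end{proof}

Next we follow particles in time. For $|x|\le2$ let $T^x\ni t_*$ be compact intervals of length at most $20$. Assume that they depend only on $\max\{|x|,1\}$, and shrink as this number grows. Put $\Omega_t=\{x:t\in T^x\}$ and
\[
d(x)=\int_{T^x}\cD\,dt,\qquad\Theta(x)=\int_{T^x}\theta\,dt,\qquad V(x)=\sup_{T^x}v .
\]

\begin{lemma}\label{rep}
Suppose that $\int_{\Omega_t}\eta_*\,dx\le1$ for all $t$. Then
\[
V(x)\le C\big(v(t,x)+\Theta(x)\big)\ \text{ for every }t\in T^x,\qquad\osc_{T^x}\sqrt v\le\sqrt{d\,\Theta},\qquad\int_{-2}^2(V+\Theta)\,dx\le C .
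\]
\end{lemma}

\begin{proof}
Let $I=\int_{t_*}^tP\,ds$. By \eqref{sys},
\begin{equation}\label{kaz}
(ve^I)_t=\theta e^I,\qquad I_x=u(t_*,\cdot)-u(t,\cdot).
\end{equation}
So $\osc_{\Omega_t}I\le C$. For $t\in T^0$, the integrals of $v$ and $\theta$ over $[-1,1]$ lie in $[c,C]$. Hence $m(t)=\int_{-1}^1ve^I\,dx$ is comparable to $e^{I(t,0)}$, and $0\le m'\le Cm$. It follows that $|I|\le C$ for $t\in T^x$. Now \eqref{kaz} gives the first bound. The second follows from $|(\sqrt v)_t|\le\frac12\sqrt{\theta\cD}$. The third follows from the first with $t=t_*$.
\end{proof}

By \eqref{pt}, wherever $1/K\le v\le K$ we have
\begin{equation}\label{crude}
|\bff|\le C_K\big(1+\cD+(\theta+u^2)^2\big).
\end{equation}

\begin{proof}[Proof of Proposition \ref{noinv}]
Take $x_0=0$, and put
\[
H(t,r)=\int_{-r}^r\eta_*\,dx,\qquad D_1(t)=\int_{-2}^2\cD\,dx,\qquad B=\{t\in T:D_1(t)>1\}.
\]
Then $|B|\le\epsilon$. Let $T^x$ be the largest subinterval of $T$ containing $t_*$ on which $H(t,\max\{|x|,1\})\le1$. Lemma \ref{rep} applies. Hence, for a large constant $K$, the set $\mathcal A=\{|x|\le2:\mathcal M(V1_{[-2,2]})\le K\}$ omits measure at most $1/10$ of $[-2,2]$. By Lemma \ref{inst}(ii) with $\cI=\Omega_t$,
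\[
\int_{\mathcal A}\int_{B\cap T^x}(\theta+u^2)^2\,dt\,dx\le C\int_B(1+D_1)\int_{\Omega_t}(\theta+u^2)\,dx\,dt\le C\epsilon .
\]
By Chebyshev's inequality there is $r\in(1,2)$ such that at both points $x=\pm r$,
\[
\Theta\le C,\qquad d+\eta_*(t_*,x)+\int_{B\cap T^x}(\theta+u^2)^2\,dt\le C\epsilon .
\]
At these points Lemma \ref{rep} gives $|v-1|\le C\sqrt\epsilon$ on $T^r$. Thus $\int_{B\cap T^r}|\bff|\,dt\le C\epsilon$ by \eqref{crude}. For $t\in T^r\setminus B$, Lemma \ref{inst}(i) gives at the same points
\[
|q_*|+|P-1|^2+u^2+J^2\le C\big(H(t,r)+D_1(t)+\epsilon+\cD\big).
\]
The first law in \eqref{bal} now yields $H(t,r)\le C\epsilon+C\big|\int_{t_*}^tH(s,r)\,ds\big|$ on $T^r$. By Gronwall's inequality, $H(t,r)\le C\epsilon<1$ there. Since $H$ is continuous, $T^r=T$.
\end{proof}

The proof also shows that
\begin{equation}\label{goodp}
\int_T|q_*|\,dt\le C\epsilon,\qquad\int_T|\bff|\,dt\le C\sqrt\epsilon\qquad\text{at }x=r .
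\end{equation}

\begin{lemma}\label{box}
Let $|T|\le10$, and suppose that
\[
\sup_T\int_{x_0-2}^{x_0+2}\eta_*\,dx+\int_T\int_{x_0-2}^{x_0+2}\cD\,dx\,dt\le\epsilon,
\]
with $\epsilon$ sufficiently small. Define $d$ and $\Theta$ with $T^x=T$. Then the following hold for $|x-x_0|\le2$.

\emph{(i)} For all $s,t\in T$, $\big|\int_s^tq_*\big|\le C\epsilon$ and $\big|\int_s^t\bff\big|\le C\sqrt\epsilon$.

\emph{(ii)} $\Theta(x)\le C$.

\emph{(iii)} If $|T|\ge5$, then $\int_Tp\,dt\le C(1+d)$ and
\[
\sup_T\Phi(v)\le C\Big\{d+\Big(\int_T(P-1)\,dt\Big)^2+\Big(\int_T(\theta-1)\,dt\Big)^2\Big\}\le C(1+d).
\]
\end{lemma}

\begin{proof}
(i) Integrate \eqref{bal} over the rectangle between $x$ and the particle in \eqref{goodp}. Use $|u|+|v-1|+|S|\le C(\sqrt{\eta_*}+\eta_*)$.

(ii) Let $T=[t',t'']$, $Q=\int_{t'}^tq_*\,ds$ and $F(x)=\int_T(\frac12u^2+\nu\Phi(\theta))\,dt$. Since
\[
vq_*=(\theta-v)u-\big(\tfrac12u^2+\nu\Phi(\theta)\big)_x,
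\]
an integration by parts in time gives
\[
F'=\int_T(\theta-v)u\,dt-(vQ)(t'',\cdot)+\int_Tu_xQ\,dt .
\]
On the box, $|Q|\le C$ and $\sup_x|u|\le C+\int|u_x|\,dx$. Also $\Theta\le C(1+F)$. By \eqref{pt} and Lemma \ref{rep},
\[
\int|F'|\,dx\le C+C\iint|u_x|\le C+C\int\sqrt{d\,V\Theta}\,dx\le C+C\sqrt{1+\sup F}.
\]
As $\int F\le C$ and $\sup F<\infty$, we conclude that $F\le C$.

(iii) Let $\Pi=\int_Tp\,dt$ and $\pi=\int_T(P-1)\,dt$. By (i), $|\pi|\le1$. From $(\ln v)_t=u_x/v=p-P$ and \eqref{pt},
\[
\osc_T\ln v\le\sqrt{d\,\Pi},\qquad\big|\Pi-|T|\big|\le|\pi|+\sqrt{d\,\Pi}.
\]
Hence $\Pi+1/\Pi\le C(1+d)$. By (ii) and Lemma \ref{inst}(i), $c\le\Theta\le C$. Since $\Theta=\int_Tpv\,dt$, the function $v(\cdot,x)$ takes the value $\Theta/\Pi$. Therefore $|\ln v|\le C(1+d)$ on $T$, and Lemma \ref{rep} gives $v\le C(1+d)$. This proves the claim when $d\ge1$. When $d\le1$, the same relations give $|\ln v|\le C(\sqrt d+|\pi|+|\Theta-|T||)\le C$.
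\end{proof}

\subsection{Relative entropy method}

Fix an interval $Z$, and let $X(t)$ be $C^1$ with $[X-L,X+L]\subset Z$. From now on $z,b,a,\bar U$ are evaluated at $x-X(t)$ on $Z$, and a prime denotes $\partial_x$. Thus $a'=\lambda z'+\lambda'b'\le C\lambda\delta$. We compute $\frac d{dt}\cF$ in two ways.

Up to a term independent of $U$, $\Lambda$ is the scalar product of $(\eta_*,u,v-1,S)$ with
\[
\bk=a\,(1,\,-\bar u,\,\bar p-1,\,1-\bar\theta).
\]
Moreover $\bk\cdot\bff=a\,(q^0-(\bar p-1)\bar u)$, where $q^0=(P-\bar p)\psi-J\zeta$. So \eqref{bal} gives
\begin{equation}\label{form1}
\frac{d\cF}{dt}=-\int_\R a\bar\theta\,\cD\,dx+\int_Z\bk'\cdot\bff\,dx+\mathcal B+\dot XY-(p_--1)u_- .
\end{equation}
Here
\[
Y=-\int_Z(z'\partial_z\Lambda+b'\partial_b\Lambda)\,dx,
\]
and $\mathcal B$ is the sum, over the two endpoints of $Z$, of $[\bk]\cdot\bff$, where $[\bk]$ is the jump of $\bk$.

For the second form, \eqref{sys} and \eqref{bal} give, for any smooth $\bar U(t,x)$,
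\[
\eta_t+q^0_x=-\bar\theta\cD-\bar u_x(P-\bar p)-(\bar u_t+\bar p_x)\psi+\bar\theta_xJ+\bar p_t\phi-\bar\theta_t(S-\bar S).
\]
For the traveling wave, put
\[
q=q^0+\bar u_x\psi/\bar v+\bar J\zeta=(P-\bar P)\psi-(J-\bar J)\zeta,
\]
and insert $\bar u_t=-\bar P_x$ and $\bar J_x=\bar S_t-\bar\cD$. The result is
\[
\eta_t+q_x=-\bar u_x\,p(U|\bar U)+\bar S_t\,\theta(U|\bar U)-\mathcal V .
\]
Here $p(U|\bar U)$ and $\theta(U|\bar U)$ are the remainders in the first-order Taylor expansions of $p$ and $\theta$ in the variables $(v,S)$; the linear terms cancel because $\theta_v=-p_S$ in these variables. The dissipative term is
\[
\mathcal V=\frac{\bar\theta}{v\theta}\Big(u_x-\frac\theta{\bar\theta}\bar u_x\Big)\Big(u_x-\frac{v\theta}{\bar v\bar\theta}\bar u_x\Big)
+\frac{\nu\bar\theta}{v\theta^2}\Big(\theta_x-\frac\theta{\bar\theta}\bar\theta_x\Big)\Big(\theta_x-\frac{v\theta^2}{\bar v\bar\theta^2}\bar\theta_x\Big).
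\]
Let $r$ be a lower bound for the distance from $X$ to $\R\setminus Z$. At times when $u$ and $\theta$ are bounded by $C$ on $Z$, we obtain
\begin{equation}\label{form2}
\begin{aligned}
\frac{d\cF}{dt}={}&\int_Z\Big\{a'(q-\sigma\eta)+a\big(\delta z'\,p(U|\bar U)-\sigma\bar S'\,\theta(U|\bar U)-\mathcal V\big)\Big\}dx\\
&-\int_{\R\setminus Z}a\bar\theta\,\cD\,dx+(\dot X-\sigma)Y+\mathcal B+O(e^{-c\delta r}).
\end{aligned}
\end{equation}

\subsection{Contraction property}

\begin{lemma}\label{frozen}
In any step, for all $t\in T_n$,
\[
\cF_0(t;X_n)-\cF_0(t_n;X_n)\le-\frac12\int_{t_n}^tD\,ds+C\delta^{13/20}.
\]
In a violent step, $\cF_0(t_{n+1};X_{n+1}^-)\le\cF_0(t_n;X_n)-\frac14\delta^{1/2}$.
\end{lemma}

\begin{proof}
Integrate \eqref{form1} with $X\equiv X_n$. The first component of $\bk$ has total variation at most $2\lambda$, and the other components have total variation at most $C\delta$. By \eqref{core}, Lemma \ref{box}(i) applies with $\epsilon=C\delta^{2/5}$. So the flux terms contribute at most $C\lambda\delta^{2/5}+C\delta$. In a violent step $\int_{T_n}D=\delta^{1/2}$, and the move to $X_n+10$ costs at most $10g$.
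\end{proof}

Now let $T=T_n$ be calm. We call a compact interval $Z\supset[X_n-L,X^-_{n+1}+L]$ \emph{quiet} if
\[
\int_{x-2}^{x+2}\eta_*(t,y)\,dy\le\delta^{1/3}\qquad\text{for all }x\in Z,\ t\in T .
\]
By \eqref{core}, $[X_n-L,X^-_{n+1}+L]$ itself is quiet. Given a quiet $Z$, put
\[
B=\{t\in T:D(t)>1\},\qquad d(x)=\int_T\cD\,dt,\qquad\Sigma=\{x\in Z:\mathcal M(d\,1_Z)>1\}.
\]
We split the perturbation into its acoustic part and the rest:
\[
w=\frac1\mu\Big(\psi+\frac{\nu(\gamma-1)}{c_*}\zeta\Big),\qquad\Gamma=|U-\bar U-w\br|^2 .
\]
The linear form $w$ equals $1$ on $\br$. By the Cauchy--Schwarz inequality, $\mu w_x^2\le\psi_x^2+\nu\zeta_x^2$. Finally, let $G(t)=D(t)$ for $t\in B$, and for $t\notin B$ let
\[
G(t)=\int_Z\Big(\frac{\psi_x^2+\zeta_x^2}v+\delta z'w^2\Big)dx+\int_{Z\setminus\Sigma}a'\Gamma\,dx+\int_{\R\setminus Z}\cD\,dx+\delta|\dot X-\sigma|^2 .
\]

\begin{lemma}\label{calm}
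The constant $M$ can be chosen so that the following holds. Let $T_n$ be calm, let $Z$ be quiet, and let $r\ge L$ be the distance from $[X_n,X_{n+1}^-]$ to $\R\setminus Z$. Then
\[
\cF(t_{n+1};X^-_{n+1},Z)-\cF(t_n;X_n,Z)\le-c\int_{T_n}G\,dt+Ce^{-c\delta r}.
\]
\end{lemma}

\begin{proof}
The jumps $[\bk]$ and their time derivatives are $O(e^{-c\delta r})$. An integration by parts in time and Lemma \ref{box}(i) give $|\int_T\mathcal B\,dt|\le Ce^{-c\delta r}$. It remains to estimate $\frac d{dt}\cF-\mathcal B$. We use \eqref{form1} on $B$ and \eqref{form2} off $B$.

\smallskip\noindent$\bullet$ \textbf{Exceptional particles.}
By Lemma \ref{inst}(i),
\begin{equation}\label{linf}
|u|+|\theta-1|\le C\delta^{1/12}\qquad\text{on }(T\setminus B)\times Z .
\end{equation}
On this set $\cD\le C(\psi_x^2+\zeta_x^2)/v+C\delta^2z'^2p$. By Lemma \ref{box}(iii), it follows that on $Z$
\begin{equation}\label{dd}
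d\le\tilde d+C\delta^2\big(\sup_Tz'^2\big)(1+d),\qquad\text{where }\tilde d\ge0,\quad\int_Z\tilde d\,dx\le C\int_TG\,dt .
\end{equation}
So $d\le C\tilde d$ wherever $d>\frac12$. The weak type inequality for $\mathcal M$ gives
\begin{equation}\label{sigma}
\int_\Sigma(1+d)\,dx\le C\int_{Z\cap\{d>1/2\}}d\,dx\le C\min\Big\{\int_TG\,dt,\ \delta^{1/2}\Big\}.
\end{equation}
By Lemma \ref{box}(iii) and Lemma \ref{inst}(ii),
\begin{equation}\label{off}
c\le v\le C,\qquad\theta+u^2\le C(1+D(t))\qquad\text{on }T\times(Z\setminus\Sigma).
\end{equation}
For $t\notin B$ put $\mathcal R(t)=\lambda\delta\int_\Sigma(v+1/v)\,dx$. Lemma \ref{box}(iii), \eqref{linf} and \eqref{sigma} give
\begin{equation}\label{R}
\int_{T\setminus B}\mathcal R\,dt\le C\lambda\delta\int_TG\,dt .
\end{equation}

\smallskip\noindent$\bullet$ \textbf{Times in $B$.}
We have $|\bk'|\le Ca'$ and $|Y|\le C\lambda$. The suprema of $a'$ over the unit cells of $Z$ sum to at most $C\lambda$. By \eqref{crude} and \eqref{off}, the integral of $|\bff|$ over the part of a unit cell outside $\Sigma$ is at most $C(1+D)$. Since $D>1$ on $B$, \eqref{form1} gives
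\[
\frac{d\cF}{dt}-\mathcal B\le-\frac14D+\int_\Sigma\bk'\cdot\bff\,dx\qquad\text{on }B .
\]
The last term is controlled only after integration in time. Fix $x\in\Sigma$. As $X$ is monotone, the function $t\mapsto\bk'(t,x)$ has supremum and total variation at most $C\lambda\delta$. So Lemma \ref{box}(i) gives $|\int_T\bk'\cdot\bff\,dt|\le C\lambda\delta$. Off $B$ we have $|\bff|\le C(1+p+\cD)$, by \eqref{pt} and \eqref{linf}. So $\int_{T\setminus B}|\bk'\cdot\bff|\,dt\le C\lambda\delta(1+d)$. Subtracting, and using \eqref{sigma}, we obtain
\begin{equation}\label{badt}
\int_B\Big(\frac{d\cF}{dt}-\mathcal B\Big)dt\le-\frac14\int_BG\,dt+C\lambda\delta\int_TG\,dt .
\end{equation}

\smallskip\noindent$\bullet$ \textbf{Bounds on $w$.}
In the rest of the proof $t\notin B$. We have $\int_{Z\setminus\Sigma}z'(\psi^2+\zeta^2)\le CG/\delta$ and $|\Sigma|\le C\delta^{1/2}$. So $\psi^2+\zeta^2\le CG/\delta$ at some point within distance $1/\delta$ of $X$. Since $\int_x^{x'}v\le C(1+x'-x)$ in $Z$, it follows that
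\begin{equation}\label{pin}
\psi^2+\zeta^2\le C\big(\delta^{-1}+|x-X|\big)\,G\qquad\text{on }Z .
\end{equation}
Extend $w$ continuously by constants outside $Z$. Then $w^2$ obeys \eqref{pin} on all of $\R$. By \eqref{core}, \eqref{linf} and \eqref{off},
\begin{equation}\label{w2}
\int_\R z'w^2+\int_{Z\setminus\Sigma}z'\Gamma\le CA^2,\qquad\int_{|x-X|\le L}\eta\le C\delta^{2/5},
\end{equation}
with constants independent of $M$. We also have $w^2\le C\eta$ on $Z$. From \eqref{pin} and \eqref{w2},
\begin{equation}\label{w3}
\begin{gathered}
\lambda\int z'|w|^3\le C\lambda A\Big(\int z'w^4\Big)^{1/2}\le CG,\qquad\int_{|x-X|>L}z'w^2\le e^{-c\delta L}G,\\
\lambda'\int b'\big(|w|^3+\delta w^2\big)\le C\lambda'\big(\delta^{1/5}\sqrt L+\delta L\big)G=o(1)\,G .
\end{gathered}
\end{equation}

\smallskip\noindent$\bullet$ \textbf{The integrand of \eqref{form2}.}
At the state $U_+$, the quadratic part of $c_*\eta-(p-\bar p)\psi$ is
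\[
\frac{c_*}2\Big\{\Big(\phi+\frac\psi{c_*}\Big)^2+c_v\Big(\zeta-\frac{\gamma-1}{c_*}\psi\Big)^2\Big\}.
\]
Its kernel is spanned by $\br$, so it is at least $c\Gamma$. Since its gradient vanishes on the kernel, the cubic term along $\br$ can be computed on any curve tangent to $\br$. On the isentrope with $\psi=w$ and $\phi=-w/c_*$ we have
\[
p-\bar p=c_*w+\beta w^2+O(w^3),\qquad \eta=w^2+\frac{\beta}{3c_*}w^3+O(w^4).
\]
Taylor's formula therefore gives, on $Z\setminus\Sigma$,
\begin{equation}\label{taylor}
\begin{gathered}
(p-\bar p)\psi-\sigma\eta\le\tfrac23\beta w^3-c\Gamma+C(\delta w^2+w^4),\qquad|\theta(U|\bar U)|\le C(w^2+\Gamma),\\
|p(U|\bar U)-\beta w^2|+|\eta-w^2|\le C\big(\Gamma+|w|\sqrt\Gamma+\delta w^2+|w|^3\big).
\end{gathered}
\end{equation}
This argument applies when $|\phi|$ is below a small constant. Otherwise $c\le\Gamma\le C$, $\eta\ge c$ and $(p-\bar p)\psi=o(1)$, by \eqref{linf} and \eqref{off}, so \eqref{taylor} still holds.

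On all of $Z$, Young's inequality, \eqref{linf} and $|\bar U'|\le C\delta z'\le C\delta^2$ give
\[
a'\big(q-(p-\bar p)\psi\big)-a\mathcal V\le-(1-o(1))\frac{\psi_x^2+\nu\zeta_x^2}v+C\delta a'\,\frac{|U-\bar U|^2}v .
\]
On $\Sigma$, the last term and the remaining terms of the integrand of \eqref{form2} are bounded by $C\lambda\delta(v+1/v)$. So is $\beta z'(\delta w^2+\lambda|w|^3)$. Off $\Sigma$ we use \eqref{taylor}, together with $|w|=o(1)$ and
\[
\delta z'|w|\sqrt\Gamma\le\lambda\delta z'w^2+(\delta/\lambda)z'\Gamma .
\]
Let $W=w/A$, regarded as a function of $z\in(0,1)$. By \eqref{w3} and $\lambda A=\delta$, the first line of \eqref{form2} is at most
\begin{equation}\label{line1}
-\int_Z\frac{\psi_x^2+\nu\zeta_x^2}v-c\int_{Z\setminus\Sigma}a'\Gamma+\beta\delta A^2\int_0^1\Big(W^2+\frac23W^3\Big)dz+o(1)\,G+C\mathcal R .
\end{equation}

\smallskip\noindent$\bullet$ \textbf{The shift.}
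Let $y=\int_0^1(W^2+2W)\,dz$, so that $\delta Ay=\int z'(\lambda w^2+2\delta w)\,dx$. On $Z\setminus\Sigma$, \eqref{dz} and Lemma \ref{prof} give $\partial_z\eta=2\delta w+O(\delta(\sqrt\Gamma+w^2+\delta|w|))$. With \eqref{taylor}, this yields
\[
|\partial_z\Lambda-\lambda w^2-2\delta w|\le C\big(\lambda|w|+\lambda\sqrt\Gamma+\delta\big)\sqrt\Gamma+o(1)\big(\lambda|w|+\delta\big)|w| .
\]
By \eqref{w2} and the Cauchy--Schwarz inequality, the integral of the right side against $z'$ is at most
\[
C\delta\sqrt{G/\lambda}+o(1)\sqrt{\delta G}=o(1)\sqrt{\delta G}.
\]
By \eqref{w3}, the region $|x-X|>L$ contributes $o(1)\sqrt{\delta G}$ to $\delta Ay$. By \eqref{pin} and \eqref{w2},
\[
\int_{Z\setminus\Sigma}b'\partial_b\Lambda\le C\frac{\lambda'}L\,\delta^{1/5}\Big(L^2G+\frac L{\lambda'}G\Big)^{1/2}\le C\delta^{8/15}\sqrt G .
\]
The set $\Sigma$ contributes at most $C\lambda\delta\int_\Sigma(1+\Phi(v))\le C\min\{\mathcal R,\lambda\delta\}$ to each of $Y$, $Y_0$ and $\delta Ay$. Altogether,
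\[
|Y_0+\delta Ay|^2+|Y-Y_0|^2\le\delta\,\big(o(1)G+C\mathcal R\big).
\]
Equation \eqref{ode} now gives
\begin{equation}\label{shift}
(\dot X-\sigma)Y\le-\frac M{2\delta}Y_0^2+\frac M{2\delta}(Y-Y_0)^2\le-\frac\delta{4M}|\dot X-\sigma|^2-\frac M8\delta A^2y^2+M\big(o(1)G+C\mathcal R\big).
\end{equation}

\smallskip\noindent$\bullet$ \textbf{Conclusion.}
Define $\Xi$ by
\[
\beta\delta A^2\,\Xi=\frac{20}{19}\int_Z\frac{\psi_x^2+\nu\zeta_x^2}v\,dx .
\]
Let $\tilde w(X)=w(X)$, $\tilde w_x=\min\{1,v^{-1/2}\}\,w_x$ and $\tilde W=\tilde w/A$. By Lemma \ref{prof},
\[
\int_0^1z(1-z)\tilde W_z^2\,dz=(1+O(\delta))\frac\mu{\beta\delta A^2}\int\tilde w_x^2\,dx\le\Xi .
\]
Since $(\sqrt v-1)^2\le\Phi(v)$ and $Z$ is quiet,
\[
|w-\tilde w|^2\le C\delta^{1/3}\big(1+|x-X|\big)\int_Z\frac{w_x^2}v\,dx .
\]
Hence $\|W-\tilde W\|_6^2\le C\delta^{1/3}\Xi$. By \eqref{w2}, $\|W\|_2\le K$ with $K$ independent of $M$. So Lemma \ref{poin} applies, and we choose $M=8\beta M_0$. Since $\frac9{10}\cdot\frac{20}{19}<1$, it follows from \eqref{form2}, \eqref{line1} and \eqref{shift} that
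\[
\frac{d\cF}{dt}-\mathcal B\le-cG+C\mathcal R+Ce^{-c\delta r}\qquad\text{on }T\setminus B .
\]
Together with \eqref{R} and \eqref{badt}, this proves the lemma.
\end{proof}

\subsection{The tails of the profile}

Fix an integer $N$. For a calm step $n<N$, let $r_n^\pm\in[L,L+N]$ be the largest numbers for which
\[
Z_n=[X_n-r_n^-,\,X_{n+1}^-+r_n^+]
\]
is quiet. Put $r_n=\min r_n^\pm$ and $\cG_n=\int_{T_n}G\,dt$, where $G$ is formed with $Z_n$. For a violent step put $r_n=L$ and $\cG_n=\delta^{1/2}$. In either case, add $g$ to $\cG_n$ if the shift jumps at $t_{n+1}$.

\begin{lemma}\label{window}
Let $0\le k\le n\le N-1-k$. If $\cG_m\le(L+k)^{-4}$ whenever $|m-n|\le k$, then $r_n\ge L+k$.
\end{lemma}

\begin{proof}
Put $\rho_0=L+k$. Since $\rho_0^{-4}<g$, these steps are calm and have no jumps. Consider one of them. Let $\cI=[X_m-\rho,X_{m+1}]$ or $\cI=[X_m,X_{m+1}+\rho]$, with $L\le\rho\le\rho_0$, and suppose that $\cI\subset Z_m$. We claim that at some time in $T_m$,
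\begin{equation}\label{restore}
\int_{\cI'}\eta_*\,dx\le C\delta^{2/5}\qquad\text{for every unit interval }\cI'\subset\cI .
\end{equation}

Choose $s,t\in T_m$ with $t-s\ge5$ and $G(s),G(t)\le\rho_0^{-4}$. These times are not in $B$, and \eqref{pin} gives $|\psi|+|\zeta|\le C\rho_0^{-3/2}$ on $\cI$ at both of them. Hence
\[
\int_\cI|u(t,x)-u(s,x)|\,dx\le C\rho_0^{-1/2}+C\delta\le C\delta^{1/2}.
\]
At $x=X_m$, \eqref{core} and Lemma \ref{box}(i) give $|\int_s^t(P-1)|\le C\delta^{1/5}$. By the momentum equation, the same bound holds on all of $\cI$. Next, by Lemma \ref{box}(ii), \eqref{pin} and $|B|\le\cG_m$,
\[
\int_{\cI'}\Big(\int_s^t(\theta-1)\Big)^2dx\le C\int_s^t\!\!\int_{\cI'}|\theta-1|\le C\delta .
\]
Also $\int_{\cI'}d\le\delta^{1/2}$. Lemma \ref{box}(iii), applied on $[s,t]$, now gives $\int_{\cI'}\Phi(v(t,x))\,dx\le C\delta^{2/5}$. Since $|u|+|\theta-1|\le C\delta$ on $\cI$ at time $t$, \eqref{restore} follows.

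Now apply Proposition \ref{noinv} on $T_m\cup T_{m+1}$, or on $T_{m-1}\cup T_m$, starting from this time. Whenever $[x-3,x+3]\subset\cI$, we get
\[
\int_{x-2}^{x+2}\eta_*\le C\delta^{2/5}\le\delta^{1/3}
\]
throughout the adjacent step. The shift advances by at least $10$ in each step. Hence, for $L\le\rho\le\rho_0-1$,
\[
r_m^-\ge\rho\ \Longrightarrow\ r_{m+1}^-\ge\rho+1,\qquad\qquad r_m^+\ge\rho\ \Longrightarrow\ r_{m-1}^+\ge\rho+1 .
\]
Iterate the first implication from $m=n-k$, and the second from $m=n+k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
Suppose that $Z$ and $Z'$ contain $[X-r,X+r]$, with $r\ge L$, and that $\int\eta_*\le1$ on every unit interval in $Z\cup Z'$. Then \eqref{dz} gives
\[
|\cF(t;X,Z)-\cF(t;X,Z')|\le Ce^{-c\delta r}.
\]
Between two calm steps with no jump, we pass from $Z_n$ to $Z_{n+1}$, at a cost of at most $C(e^{-c\delta r_n}+e^{-c\delta r_{n+1}})$. At every other junction, and at the times $0$ and $t_N$, we pass through $\cF_0$. This costs at most $Ce^{-c\delta L}=o(1)g$. Summing Lemmas \ref{frozen} and \ref{calm} and \eqref{jump}, we find
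\[
\cF_0(t_N;X_N)+c\sum_{n<N}\cG_n\le\cF_0(0;0)+5g+C\sum_{n<N}e^{-c\delta r_n}.
\]
By Lemma \ref{window}, for $1\le k\le N$,
\[
\#\{n<N:r_n<L+k\}\le2k+(2k+1)(L+k)^4\sum_{m<N}\cG_m .
\]
Multiply by $e^{-c\delta(L+k-1)}$, sum over $k$, and add $Ne^{-c\delta(L+N)}$ for the steps with $r_n=L+N$. This gives $\sum e^{-c\delta r_n}\le\delta^2(1+\sum\cG_n)$. Therefore
\begin{equation}\label{sum}
\cF_0(t_N;X_N)+c\sum_{n<N}\big(\cG_n+e^{-c\delta r_n}\big)\le\cF_0(0;0)+\tfrac12
\end{equation}
for every $N$. Lemmas \ref{frozen} and \ref{forward} extend the bound on $\cF_0$ to all $t\in[t_N,t_{N+1})$.
\end{proof}

\subsection{Large-time behavior}

We prove Proposition \ref{large}. In this subsection $K$ denotes constants that may depend on the solution and on $\delta$, and $\|\cdot\|$ is the $L^2(\R)$ norm.

By \eqref{sum}, there are only finitely many violent steps and jumps. Also, the set $\{t:D(t)>1\}$ has finite measure, and $\dot X-\sigma$ is square integrable near $t=\infty$. By Proposition \ref{apriori}, the relative entropy with respect to $\bar U(\cdot-X(t))$ is at most $K$. For a unit interval $\cI$, put $D_\cI=\int_\cI\cD\,dx$. The shift advances by at least $10$ in each step, so \eqref{dd} and \eqref{sum} give
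\begin{equation}\label{cell}
\sup_t\int_\cI\eta_*\,dx+\int_0^\infty D_\cI\,dt\le K\qquad\text{uniformly in }\cI .
\end{equation}

\smallskip\noindent$\bullet$ \textbf{Bounds on $v$.}
We argue as in \cite{Ji}. Let $I=\int_0^tP\,ds$. Then $(\ln v+I)_t=p$, and $\int_\cI p\ge\exp\int_\cI\ln p\ge1/K$. Together with the proof of Lemma \ref{rep}, this gives for $s<t$
\[
(t-s)/K-K\le I(t,x)-I(s,x)\le K(t-s+1).
\]
Let $m(t)=\sup_\cI v$. By \eqref{pt}, $\osc_\cI\sqrt\theta\le K\sqrt{mD_\cI}$, so $\theta\le K(1+mD_\cI)$ on $\cI$. Now \eqref{kaz} gives $m(t)\le K+K\int_0^tmD_\cI\,ds$, and \eqref{cell} yields $v\le K$.

In each unit time interval, $D_\cI\le K$ for at least half of the time, and at those times $\theta\ge1/K$ on $\cI$. So \eqref{kaz} also gives $v\ge1/K$.

\smallskip\noindent$\bullet$ \textbf{Bounds on the derivatives.}
Let $s$ be a large time with $D(s)\le1$, and freeze $\bar p=\bar p(x-X(s))$. Put $\tilde P=P-\bar p$ and $h=\nu\theta_x/v$. From \eqref{sys},
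\[
vP_t+u_xP=\theta_t+P_{xx},\qquad vh_t+u_xh=\nu\theta_{xt},\qquad c_v\theta_t=h_x-Pu_x .
\]
Let $e_1=1+\int v(\tilde P^2+h^2)\,dx$ and $e_2=\|\tilde P_x\|^2+\|h_x\|^2$. Then $e_1(s)\le K$. On $[s,s+1]$ the entropy bound gives
\[
\theta\le K\sqrt{e_1},\qquad\|p-\bar p\|^2\le K\sqrt{e_1},\qquad\|u_x\|^2\le Ke_1 .
\]
Also $\|(\tilde P,h)\|_{L^\infty}^2\le K\sqrt{e_1e_2}$. Multiply the first two equations by $\tilde P$ and $h$, and integrate:
\[
e_1'+ce_2\le Ke_1+K\|Pu_x\|^2+K\int|u_x|\big(\tilde P^2+h^2\big)\,dx\le\tfrac c2e_2+Ke_1^3 .
\]
So $e_1$ and $\int e_2\,dt$ are bounded by $K$ on $[s,s+1/K]$. For large $t$, every interval $[t-1/K,t]$ contains such a time $s$. Hence, for large $t$,
\begin{equation}\label{H1}
\|\theta\|_{L^\infty}+\|(u_x,\theta_x)\|+\int_t^{t+1}\|(u_t,\theta_t)\|^2\,ds\le K .
\end{equation}

\smallskip\noindent$\bullet$ \textbf{Convergence.}
From now on $\bar U=\bar U(x-X(t))$ on the whole line. By \eqref{H1} and the bounds on $v$, we have $\|U-\bar U\|\le K$ for large $t$. Moreover
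\[
\|(\psi_x,\zeta_x)\|^2\le K\big(G+e^{-c\delta r_n}\big)\qquad\text{on }T_n .
\]
By \eqref{sum}, the quantity $\|(\psi,\zeta)\|_{L^\infty}^4\le K\|(\psi_x,\zeta_x)\|^2$ is integrable near $t=\infty$. By \eqref{H1} it is uniformly continuous in $t$. So it tends to $0$.

It remains to treat $v$. Fix $\tau>0$, and for $s\le t\le s+\tau$ put $\Pi=\int_s^t(P-\bar P)\,dt'$. Then $\|\Pi\|\le K\tau$, and
\[
\Pi_x=\psi(s,\cdot)-\psi(t,\cdot)+\int_s^t(\dot X-\sigma)\bar u'\,dt'
\]
tends to $0$ uniformly as $s\to\infty$. Hence so does $\Pi$. The function $\chi=ve^\Pi-\bar v$ satisfies
\[
\chi_t+\bar P\chi=\theta e^\Pi-\bar\theta+(\dot X-\sigma)\bar v',\qquad\bar P\ge1 .
\]
Therefore $\limsup_{s\to\infty}\|\phi(s+\tau)\|_{L^\infty}\le Ke^{-\tau}$. Letting $\tau\to\infty$ completes the proof of Proposition \ref{large}. \qed

\end{document}
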